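\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Om}{\Omega}
\newcommand{\vps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\ee}{\mathrm e}

\begin{document}

\title{The optimal size of the excess of the fundamental gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Andrews and Clutterbuck, the Dirichlet fundamental gap of a convex
domain in $\R^N$ of diameter $D$ is at least $3\pi^2/D^2$. Amato, Bucur and Fragal\`a
bounded the excess from below by a multiple of $w^6/D^8$, where $w$ is the width.
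We obtain the optimal order $w^2/D^4$. More precisely, the excess is at least a multiple
of $a_2^{2/3}a_N^{4/3}/D^4$, where $a_1\ge\dots\ge a_N$ are the John semi-axes, and this
is optimal for every shape of the John ellipsoid. These bounds follow from an inequality
with an absolute constant, valid for all convex potentials, in which the excess controls
the transversal variance of the ground state. In the plane we also show that the best
constant in front of $w^2/D^4$ tends to $\pi^2-6$ as $w/D\to0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

Let $\Om\subset\R^N$ be an open bounded convex set of diameter $D$, let $V:\Om\to\R$ be
convex, and let $\lambda_1<\lambda_2$ be the first two Dirichlet eigenvalues of
$-\Delta+V$. The inequality
\begin{equation}\label{f:AC}
\lambda_2-\lambda_1\ge \frac{3\pi^2}{D^2}
\end{equation}
goes back, as a conjecture, to van den Berg \cite{vdB}, Yau \cite{Yau} and
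Ashbaugh--Benguria \cite{AB}. Versions with smaller constants were deduced in
\cite{SWYY,YZ} from the log-concavity of the ground state \cite{BL}, and Lavine \cite{La}
settled the case $N=1$. Andrews and Clutterbuck \cite{AC} proved \eqref{f:AC} in every
dimension. Ni \cite{Ni} later gave an elliptic proof, and Gong--Li--Luo \cite{GLL} a
probabilistic one.

For $V=0$ and $N\ge2$, Amato, Bucur and Fragal\`a \cite[Theorem 1]{ABF} showed that
\begin{equation}\label{f:ABF}
\lambda_2-\lambda_1\ge \frac{3\pi^2}{D^2}+c_N\frac{w^6}{D^8},
\end{equation}
where $w$ is the width of $\Om$. We know of no later improvement; \eqref{f:ABF} is also
the form quoted in the recent paper \cite{CH}. For the first Neumann eigenvalue, the same
authors obtained an excess of order $a_2^2/D^4$ (see also Wang--Xu \cite{WX} for $N=2$).
Here $a_1\ge\dots\ge a_N$ are the semi-axes of the John ellipsoid of $\Om$, so that
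$2a_N\le w\le 2Na_N$. The remarks following their theorems lead to three questions:

\smallskip
\centerline{\it What is the optimal power of the width?}
\centerline{\it Can $a_2$ replace the width, as it does in the Neumann case?}
\centerline{\it Which quantitative estimate holds in the presence of a potential?}
\smallskip

Our first theorem answers the first two.

\begin{theorem}\label{t:john}
Let $N\ge2$ and $V=0$. There are dimensional constants $c_N,c_N',C_N>0$ with the following
properties.

{\rm (i)} Every open bounded convex set $\Om\subset\R^N$ satisfies
\begin{equation}\label{f:john}
\lambda_2-\lambda_1-\frac{3\pi^2}{D^2}\ \ge\ c_N\,\frac{a_2^{2/3}a_N^{4/3}}{D^4}
\ \ge\ c_N'\,\frac{w^2}{D^4}.
\end{equation}

{\rm (ii)} For all $b_1\ge\dots\ge b_N>0$ there is such a set with
$C_N^{-1}b_j\le a_j\le C_Nb_j$ for every $j$, and
$$\lambda_2-\lambda_1-\frac{3\pi^2}{D^2}\le C_N\,\frac{a_2^{2/3}a_N^{4/3}}{D^4}.$$
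\end{theorem}

Thus the optimal power of the width is $2$, and the bound $a_2^2/D^4$ fails in every
dimension $N\ge3$. Part (i) is a consequence of our answer to the third question.
An example in \cite{ABF} shows that the width cannot be used when a potential is present.
The right quantity is the transversal spread of the $L^2$-normalized ground state $u_1$.

\begin{theorem}\label{t:cov}
There is an absolute constant $c>0$ such that, for every $N\ge2$, every open bounded convex
set $\Om\subset\R^N$ and every convex $V:\Om\to\R$,
\begin{equation}\label{f:cov}
\lambda_2-\lambda_1\ge\frac{3\pi^2}{D^2}+c\,\frac{\sigma_2^2+\dots+\sigma_N^2}{D^4},
\end{equation}
where $\sigma_1^2\ge\dots\ge\sigma_N^2$ are the eigenvalues of the covariance matrix of the
probability measure $u_1^2\,dx$.
\end{theorem}

In the plane we can also identify the best constant for thin domains.

\begin{theorem}\label{t:plane}
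Let $N=2$ and $V=0$. Then
$$\lim_{t\to0^+}\ \inf\Big\{\frac{D^4}{w^2}\Big(\lambda_2-\lambda_1-\frac{3\pi^2}{D^2}\Big)
\ :\ \Om\text{ convex},\ w\le tD\Big\}=\pi^2-6 .$$
The limit is reached by intersecting a disk with thinning strips centred on a diameter.
\end{theorem}

\begin{remark}
Theorem \ref{t:cov} shows that \eqref{f:AC} is strict for every convex potential when
$N\ge2$. It is sharp up to an absolute factor on the boxes $(0,1)\times(0,\vps)^{N-1}$ with
$(N-1)\vps^2\le1$. By the uncertainty principle,
$$\sigma_2^2+\dots+\sigma_N^2\ge\frac{(N-1)^2}{4\int|\nabla u_1|^2}
\ge\frac{(N-1)^2}{4(\lambda_1-\inf V)}.$$
If $V=0$ and $r$ is the inradius, then $\lambda_1\le N(N+4)/(2r^2)$. Hence the excess is
at least $c\,r^2/(24D^4)$ in every dimension. A qualitative relative of \eqref{f:cov} is
due to Chen and Hauer \cite{CH}: for certain limits of ground state measures, they show
that equality in the gap bound forces concentration on a segment.
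\end{remark}

\begin{remark}
We have not computed the constant in \eqref{f:cov}. Theorem \ref{t:plane} is asymptotic:
we do not know whether the excess is at least $(\pi^2-6)w^2/D^4$ for every planar convex
set, and we do not determine the corresponding constant for $N\ge3$.
\end{remark}

\noindent{\bf Outline of the proof.}
The proof of \eqref{f:ABF} applies the concavity estimate of \cite{AC} on thin convex
cells. A cell of length $d$ gains only $(D-d)^3$, which produces the power $6$. We use
the equation of $u_1$ once more to obtain a linear gain. Take $D=\pi$ and
$\lambda_2-\lambda_1\le3+\vps$.

\smallskip
{\it I. A differential inequality.} On each segment in $\Om$ we take a weighted average
$\Phi$ of the defect in the concavity estimate of \cite{AC}. It satisfies a closed
differential inequality for the generator of the reflection coupling. This coupling is due
to Lindvall--Rogers \cite{LR}, and it was applied to the gap in \cite{GLL}.

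\smallskip
{\it II. The mass near the tips.} The inequality for $\Phi$ forces the coupled pair to
behave almost as in the one-dimensional model, and to turn very little. As a result, two
opposite caps of depth of order $\vps$ both have ground state mass at least $c\vps^3$.

\smallskip
{\it III. From the tips to the bulk.} As in \cite{ABF}, the diameter constraint enters
through the Pythagorean theorem. It confines the two caps to a cylinder of radius of order
$\sqrt\vps$. By localization, this cylinder carries a fixed fraction of the total mass.

\smallskip
These steps occupy Sections \ref{s:defect}, \ref{s:caps} and \ref{s:excess}.
Section \ref{s:examples} contains the examples and Section \ref{s:plane} treats the plane.
The Appendix records two bounds for the ground state semigroup.

\section{A differential inequality for the concavity defect}\label{s:defect}

In Sections \ref{s:defect} and \ref{s:caps} we assume that $D=\pi$, that $\Om$ is smooth
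and strictly convex, and that $V$ is smooth on $\overline\Om$. This suffices for our lower
bounds. Indeed, one can exhaust $\Om$ by such domains and mollify $V$; the eigenvalues
then converge, and the ground states converge in $L^2$. Unless stated otherwise, $c$ and
$C$ denote positive absolute constants. We set
$$u=u_1,\quad W=-\log u,\quad \mu=u^2\,dx,\quad L=\Delta-2\nabla W\cdot\nabla,\quad
\Gamma=\lambda_2-\lambda_1 .$$
If $u_2$ is a second eigenfunction, then $f=u_2/u$ is smooth on $\overline\Om$
\cite{SWYY}, and
\begin{equation}\label{f:eqs}
Lf=-\Gamma f,\qquad \Delta W=|\nabla W|^2+\lambda_1-V .
\end{equation}
We use the following result of Andrews and Clutterbuck \cite[Theorem 1.5]{AC}:
\begin{equation}\label{f:modulus}
\big(\nabla W(y)-\nabla W(x)\big)\cdot\frac{y-x}{|y-x|}\ge2\tan\frac{|y-x|}{2}
\qquad\text{for }x\ne y\text{ in }\Om .
\end{equation}

Let $\cO=\{(x,y)\in\Om^2:x\neq y\}$. We write its points as $x=m-se$, $y=m+se$, with
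$|e|=1$ and $0<s<\pi/2$. For $0\le t\le s$ define $A(t),\zeta(t)\in\R$ and
$b(t),n(t)\in\R^N$ by
\begin{align*}
A(t)&=W(m+te)+W(m-te)+2\log\cos t,\\
b(t)&=\nabla W(m+te)+\nabla W(m-te),\\
(2\tan t+\zeta(t))\,e+n(t)&=\nabla W(m+te)-\nabla W(m-te),\qquad n(t)\perp e .
\end{align*}
Then $\nabla_mA=b$ and $\nabla_eA=tn$, while \eqref{f:modulus} says that $A'=\zeta\ge0$.
When no argument is displayed, $b$, $\zeta$ and $n$ are evaluated at $t=s$. Consider on
$\cO$ the operator
$$\cL=\cM-\zeta\,\partial_s+\cT,\qquad \cM=\partial_s^2-2\tan s\,\partial_s,\qquad
\cT=\Delta_m^\perp-b\cdot\nabla_m-\frac ns\cdot\nabla_e,$$
where $\Delta_m^\perp$ is the Laplacian in the directions orthogonal to $e$. Finally put
$$\langle g\rangle=\frac1{\sin s}\int_0^sg(t)\cos t\,dt,\qquad
\Phi=A(s)-\langle A\rangle=\frac1{\sin s}\int_0^s\zeta(t)\sin t\,dt\ \ge0 .$$

\begin{proposition}\label{p:Phi}
On $\cO$ we have
$\displaystyle \cL\Phi\le\frac{2\Phi}{\sin^2s}-\frac13\big(\zeta^2+|n|^2\big)$.
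\end{proposition}

\begin{proof}
Let $U(t)=V(m+te)+V(m-te)$, which is nondecreasing for $t\ge0$ because $V$ is convex.
Adding the second equation in \eqref{f:eqs} at the two points $m\pm te$ gives
$$\Delta_m^\perp A(t)=-\cM A(t)+\tfrac12\big(|b(t)|^2+|n(t)|^2+\zeta(t)^2\big)
-U(t)+2\lambda_1-2 .$$
Moreover, $\cT A(t)=\Delta_m^\perp A(t)-b(s)\cdot b(t)-\frac ts\,n(s)\cdot n(t)$.
Completing the squares, we get
$$\cT A(t)\ge-\cM A(t)+\tfrac12\zeta(t)^2-\frac{t^2}{2s^2}|n(s)|^2
-\tfrac12|b(s)|^2-U(s)+2\lambda_1-2,$$
with equality for $t=s$. Both $t/s$ and $\tan t/\tan s$ are at most $\sin t/\sin s$, and
$\langle\sin^2t/\sin^2s\rangle=\frac13$. Hence
\begin{equation}\label{f:p1}
\cT\Phi\le-\cM A(s)+\langle\cM A\rangle+\tfrac12\zeta(s)^2-\tfrac12\langle\zeta^2\rangle
-\tfrac13|n(s)|^2 .
\end{equation}
Next, $\partial_s\Phi=\zeta-\Phi\cot s$. One more differentiation and one integration by
parts give
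\begin{equation}\label{f:p2}
\cM\Phi=\cM A(s)-\zeta\cot s+\Big(\frac2{\sin^2s}+1\Big)\Phi,\qquad
\langle\cM A\rangle=\zeta\cot s-\Phi .
\end{equation}
Finally, $\Phi\cot s=\langle\zeta(t)\tan t/\tan s\rangle$, so Young's inequality yields
\begin{equation}\label{f:p3}
-\zeta(s)\,\partial_s\Phi\le-\zeta(s)^2+\tfrac12\langle\zeta^2\rangle+\tfrac16\zeta(s)^2 .
\end{equation}
The statement is the sum of \eqref{f:p1}, \eqref{f:p2} and \eqref{f:p3}.
\end{proof}

We now use $\Phi$ to correct the model eigenfunction $\sin s$. Set
$$\eta(s)=\frac{\sin s+12\sin^2s-2\sin^3s}{40},\qquad G=\sin s+\eta(s)\Phi,\qquad
R=\sin s\,\Big(\frac\Phi{20}+\frac{\zeta^2+|n|^2}{120}\Big).$$

\begin{proposition}\label{p:G}
On $\cO$ we have $\cL G+3G\le-R$ and $\sin s\le G\le\sin s+6R$.
\end{proposition}

\begin{proof}
Write $q=\sin s$. Then $q\le40\eta\le11q$ and $0\le2\eta'\le\cos s$. The first of these
gives the bounds on $G$. Since $\cL\sin s=-3\sin s-\zeta\cos s$, Proposition \ref{p:Phi}
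gives
$$\cL G+3G\le-\zeta(\cos s-2\eta')-\zeta\eta'\Phi+\Phi\,\mathcal N\eta
-\frac\eta3\big(\zeta^2+|n|^2\big),$$
where $\mathcal N\eta=\cM\eta+3\eta+2\eta/q^2-2\eta'\cot s$. The first two terms on the
right are nonpositive. Moreover, $\mathcal N q^k=(k-1)(k-2)q^{k-2}+(3-k^2)q^k$, so that
$40\,\mathcal N\eta=-2q-12q^2(1-q)\le-2q$.
\end{proof}

\section{The mass of the ground state near the tips}\label{s:caps}

This section is devoted to the following estimate.

\begin{proposition}\label{p:caps}
There are absolute constants $\rho_0\in(0,\frac1{10}]$, $K\ge1$ and $c>0$ with the following
property. If $0<\rho\le\rho_0$ and $\Gamma\le3+\rho/K$, then in suitable Cartesian
coordinates $\Om\subset\{|x_1|<\pi/2\}$, and the two caps
$$\Om_\pm=\Om\cap\{\pm x_1>\tfrac\pi2-4\rho\}$$
satisfy $\mu(\Om_\pm)\ge c\rho^3$.
\end{proposition}

We first describe the coupling. The diffusion generated by $L$ is the Doob transform by
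$u$ of the killed process generated by $\Delta-V$. It never reaches $\partial\Om$, and its
semigroup $P_t$ is symmetric in $L^2(\mu)$. Starting from $z=(x,y)\in\cO$, let
$$dX_t=-2\nabla W(X_t)\,dt+\sqrt2\,dB_t,\qquad
dY_t=-2\nabla W(Y_t)\,dt+\sqrt2\,(I-2e_t\otimes e_t)\,dB_t,$$
where $B$ is a Brownian motion and $(m_t,e_t,s_t)$ are the coordinates of $(X_t,Y_t)$.
These equations hold up to the meeting time $\tau$, after which we set $Y_t=X_t$. Each of
$X$ and $Y$ is an $L$-diffusion. For $t<\tau$,
\begin{gather*}
dm_t=-b\,dt+\sqrt2\,(I-e_t\otimes e_t)\,dB_t,\qquad de_t=-\frac n{s_t}\,dt,\\
ds_t=-(2\tan s_t+\zeta)\,dt-\sqrt2\,e_t\cdot dB_t .
\end{gather*}
Thus the generator of the pair is $\cL$. Define its occupation measure $\nu_z$ on $\cO$ by
$\int\phi\,d\nu_z=\E\int_0^\tau\phi(X_t,Y_t)\,dt$, and put $F(x,y)=f(y)-f(x)$.

\begin{lemma}\label{l:occ}
Let $z\in\cO$ have $s$-coordinate $s_z$, and let $\varphi\ge0$ be a Borel function on
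$(0,\frac\pi2)$. Then
\begin{gather}
\int(3G+R)\,d\nu_z\le G(z),\qquad \Gamma\int F\,d\nu_z=F(z),\label{f:occ1}\\
\int\varphi(s)\,d\nu_z\le g_\varphi(s_z):=\int_0^{\pi/2}\tan(t\wedge s_z)\,\varphi(t)
\cos^2t\,dt\le\sin s_z\int_0^{\pi/2}\varphi(t)\cos t\,dt.\label{f:occ2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose that $\Xi\ge0$ is of class $C^2$ on $\cO$ and that $\cL\Xi\le-\phi\le0$. It\^o's
formula on an exhaustion of $\cO$ by compact sets gives $\int\phi\,d\nu_z\le\Xi(z)$.
Taking $\Xi=G$ proves the first assertion.

It is enough to prove \eqref{f:occ2} for $\varphi$ bounded and continuous. In that case
$$g_\varphi'(s)=\frac1{\cos^2s}\int_s^{\pi/2}\varphi\cos^2t\,dt\ge0,\qquad
\cM g_\varphi=-\varphi .$$
Since $\zeta\ge0$, we have $\cL g_\varphi\le-\varphi$, and we take $\Xi=g_\varphi(s)$.
The last bound in \eqref{f:occ2} follows from $\tan(t\wedge s_z)\le\sin s_z/\cos t$.
In particular $\E\tau\le\sin s_z$.

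Finally, $\E F(X_t,Y_t)=P_tf(y)-P_tf(x)=\ee^{-\Gamma t}F(z)$, and $F(X_t,Y_t)=0$ for
$t\ge\tau$. Integrating in $t$ gives the identity in \eqref{f:occ1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:caps}]
Set $\vps=\rho/K$, so that $3\le\Gamma\le3+\vps$. We may assume that $\vps$ is smaller
than any given absolute constant.

\smallskip
{\it Step 1: choice of the starting pair.} Since $f$ is Lipschitz and $G\ge\sin s$, we can
multiply $f$ by a positive constant so that $\sup_\cO F/G=1$. Let $H=G-F\ge0$. We have
$3G-\Gamma F\ge H-\vps G$, so \eqref{f:occ1} gives
\begin{equation}\label{f:H}
\int(R+H)\,d\nu_z\le H(z)+\vps G(z)\qquad\text{for all }z\in\cO .
\end{equation}
Choose $z$ with $H(z)\le\vps G(z)$. The left side of \eqref{f:H} is then at most
$2\vps G(z)$. Since $\sin s\ge F-6R$, we obtain
$$\int\sin s\,d\nu_z\ge\Big(\frac{1-\vps}{3+\vps}-12\vps\Big)G(z)\ge\frac{G(z)}4 .$$
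Let $\Sigma=\{\sin s\ge\frac14,\ \cos s\ge\frac14\}\subset\cO$. By \eqref{f:occ2}, the
complement of $\Sigma$ contributes at most $G(z)/16$ to this integral. Hence
$\nu_z(\Sigma)\ge G(z)/8$, and there is $z_0\in\Sigma$ with $R(z_0)+H(z_0)\le16\vps$.
In particular $G(z_0)\le1+96\vps\le2$.

From now on the process starts at $z_0$, and we write $\nu=\nu_{z_0}$. By \eqref{f:H}, and
by \eqref{f:occ2} together with $\tan(t\wedge s_0)\le4\sin t$,
\begin{equation}\label{f:energy}
\int\big(\zeta^2+|n|^2\big)\sin s\,d\nu\le C\vps,\qquad
\int\frac{\varphi(s)}{\sin s}\,d\nu\le4\int_0^{\pi/2}\varphi\cos^2t\,dt
\quad\text{for all }\varphi\ge0 .
\end{equation}

\smallskip
{\it Step 2: the pair becomes long without turning.} Fix a continuous function $\varphi$,
supported in $[\frac\pi2-\rho,\frac\pi2]$, with $0\le\varphi\le C\rho^{-3}$ and
$\int_0^{\pi/2}\varphi\cos^2t\,dt=1$. The function $g=g_\varphi$ equals $\tan s$ on
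$[0,\frac\pi2-\rho]$ and satisfies
$$\cM g=-\varphi,\qquad \sin s\le g\le\tan s,\qquad
0\le g'\le C\min\{\cos^{-2}s,\ \rho^{-2}\}.$$
Let $\chi_t=(1-\rho^{-1/2}|e_t-e_0|)_+$ for $t<\tau$, and $\chi_t=0$ afterwards. On
$[0,\tau)$ this process is locally Lipschitz, with $|\dot\chi_t|\le\rho^{-1/2}|n|/s_t$.
For $\xi=\sin$ and for $\xi=g$, the Cauchy--Schwarz inequality and \eqref{f:energy} give
\begin{align*}
\mathcal E_\xi&:=\int\Big(\zeta\,\xi'(s)+\frac{\xi(s)|n|}{s\sqrt\rho}\Big)d\nu\\
&\le C\sqrt\vps\,\Big(\int_0^{\pi/2}\Big(\xi'(t)^2+\frac{\xi(t)^2}{\rho\,t^2}\Big)
\cos^2t\,dt\Big)^{1/2}\le C\sqrt{\frac\vps\rho}=\frac C{\sqrt K}.
\end{align*}
We apply It\^o's formula to $\ee^{3t}\chi_t\sin s_t$ on $[0,1]$, and to $\chi_tg(s_t)$ on
$[1,T]$. Both processes tend to $0$ as $t\uparrow\tau$, and the stochastic integrands are
bounded. We get
\begin{align*}
\E[\chi_1\sin s_1]&\ge\ee^{-3}\sin s_0-\mathcal E_{\sin},\\
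\E\int_1^T\chi_t\varphi(s_t)\,dt&\ge\E[\chi_1g(s_1)]-\E\,g(s_T)-\mathcal E_g .
\end{align*}
By \eqref{f:occ2}, $\int_0^\infty\E\,g(s_t)\,dt\le1$. So we can choose $T\in[2,202]$ with
$\E\,g(s_T)\le\frac1{200}$. Since $g\ge\sin$ and $\sin s_0\ge\frac14$, a large absolute
constant $K$ gives
$$\E\int_1^T\chi_t\varphi(s_t)\,dt\ge\frac{\ee^{-3}}4-\frac1{200}-\frac C{\sqrt K}
\ge\frac1{200}.$$
Therefore, at some deterministic time $t\ge1$, the event
$\{s_t\ge\frac\pi2-\rho,\ |e_t-e_0|\le\sqrt\rho\}$ has probability at least $c\rho^3$.

\smallskip
{\it Step 3: conclusion.} Take $e_0$ as the first coordinate direction, and translate so
that $\Om\subset\{|x_1|<\pi/2\}$. On the event above,
$$(Y_t-X_t)\cdot e_0\ge(\pi-2\rho)\big(1-\tfrac\rho2\big)>\pi-4\rho ,$$
so that $X_t\in\Om_-$ and $Y_t\in\Om_+$. By Lemma \ref{l:harnack} in the Appendix, the laws
of $X_t$ and $Y_t$ are bounded above by $\ee^{\pi^2}\mu$. Hence $\mu(\Om_\pm)\ge c\rho^3$.
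\end{proof}

\section{Estimate of the excess in $N$ dimensions}\label{s:excess}

We need two classical tools. The first is the localization theorem of Kannan, Lov\'asz and
Simonovits \cite[Section 2]{KLS}. Let $f_1,\dots,f_4\ge0$ be continuous on $\R^N$. If the
inequality $\int f_1\int f_2\le\int f_3\int f_4$ holds on every segment, for every measure
of the form $\ee^{\gamma t}dt$, then it holds on every convex body for Lebesgue measure.

The second tool is the inequality \cite{LS,Gu}
\begin{equation}\label{f:LS}
1-\theta(tB)\le(1-\theta(B))^{(t+1)/2},\qquad t\ge1,
\end{equation}
valid for any log-concave probability measure $\theta$ and any Euclidean ball $B$ centred at
the origin.

\begin{proof}[Proof of Theorem \ref{t:cov}]
We keep the setting of Section \ref{s:defect}. Since $\sum_j\sigma_j^2\le\pi^2$, we may
assume that $K(\Gamma-3)<\rho_0$. Fix $\rho$ with $K(\Gamma-3)<\rho\le\rho_0$. It suffices
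to show that $\sum_{j\ge2}\sigma_j^2\le C\rho$.

Write $x=(x_1,x')$ in the coordinates of Proposition \ref{p:caps}. If $x\in\Om_-$ and
$y\in\Om_+$, then
$$|x'-y'|^2\le\pi^2-(\pi-8\rho)^2\le16\pi\rho .$$
Both caps are nonempty. After a translation in $x'$, they are therefore contained in the
convex body $Z=\overline\Om\cap\{|x'|\le15\sqrt\rho\}$.

Let $\chi_\pm$ be continuous functions of $x_1$ with values in $[0,1]$, equal to $1$ where
$\pm x_1\ge\frac\pi2-4\rho$ and to $0$ where $\pm x_1\le\frac\pi2-5\rho$. Extend $u$ by
zero. We claim that, for every segment $I$ and every weight $p=u^2\ee^{\gamma t}$ on it,
\begin{equation}\label{f:needle}
\int_I\chi_-p\ \int_I\chi_+p\le C\rho^6\Big(\int_Ip\Big)^2 .
\end{equation}
Suppose that the left side is positive. The sets $I\cap\{\chi_\pm p>0\}$ lie on a chord of
$\Om$ and are at distance at least $\pi-10\rho$ from each other. So each has length at most
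$10\rho$. Take $x=m-se$ in one of them and $y=m+se$ in the other. Then
$s\ge\frac\pi2-5\rho\ge1$. Since $A$ is nondecreasing, for $0\le t\le1$ we have
$$\sqrt{p(x)p(y)}\le\frac{\cos^2s}{\cos^2t}\sqrt{p(m-te)\,p(m+te)}
\le C\rho^2\big(p(m-te)+p(m+te)\big).$$
Integrating in $t$ gives $p(x)p(y)\le C\rho^4(\int_Ip)^2$, and \eqref{f:needle} follows.

The localization theorem now yields $\mu(\Om_-)\mu(\Om_+)\le C\rho^6\mu(Z)^2$. By
Proposition \ref{p:caps}, $\mu(Z)\ge c$. The $x'$-marginal of $\mu$ is log-concave by
Pr\'ekopa's theorem, so \eqref{f:LS} implies $\int|x'|^2d\mu\le C\rho$. Finally,
$\sum_{j\ge2}\sigma_j^2\le\int|x'|^2d\mu$, because the variance of $x_1$ is at most
$\sigma_1^2$.
\end{proof}

To deduce Theorem \ref{t:john}(i) we use a directional estimate which is essentially due to
Beck \cite[Theorem 1.2]{Be}. We include a short proof.

\begin{lemma}\label{l:beck}
Let $V=0$, and suppose that $\Om$ contains an open segment $I$ of length $\ell$, parallel to
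the unit vector $v$. Then $\int(\partial_vu_1)^2\le3(\pi\lambda_1/\ell)^{2/3}$.
\end{lemma}

\begin{proof}
Let $S$ be a section of $\Om$ orthogonal to $v$, and let $0<\theta<1$. Then $\Om$ contains
the right cylinder $(1-\theta)S+\theta I$. Hence
$\lambda_1\le(1-\theta)^{-2}\lambda_1(S)+\pi^2/(\theta\ell)^2$, and so
$\lambda_1(S)\ge(1-2\theta)\lambda_1-\pi^2/(\theta\ell)^2$. Testing with $u_1$ on every
section and integrating, we find
$$\int(\partial_vu_1)^2\le2\theta\lambda_1+\frac{\pi^2}{\theta^2\ell^2}.$$
This is trivially true for $\theta\ge1$ as well. We choose
$\theta^3=\pi^2/(\lambda_1\ell^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:john}{\rm (i)}]
Let $v$ be any unit vector in the plane spanned by the two longest John axes.
Lemma \ref{l:beck} applies with $\ell=2a_2$, and the uncertainty principle gives
$$\operatorname{Var}_\mu(x\cdot v)\ge\frac1{4\int(\partial_vu_1)^2}
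\ge c\Big(\frac{a_2}{\lambda_1}\Big)^{2/3}.$$
By the min-max principle, $\sigma_2^2$ satisfies the same lower bound. Since $\Om$ contains
a ball of radius $a_N$, we have $\lambda_1\le C_Na_N^{-2}$. Theorem \ref{t:cov} then gives
the first inequality in \eqref{f:john}. The second follows from $a_2\ge a_N\ge w/(2N)$.
\end{proof}

\section{Optimality: cylinders with spherical ends}\label{s:examples}

Here $V=0$. Let $\omega\subset\R^{N-1}$ be an open convex set with
$0\in\omega\subset B_r(0)$, where $r$ is smaller than a suitable absolute constant. Let
$\phi$ be its normalized ground state, and set
$$\Om_\omega=B_{\pi/2}(0)\cap(\R\times\omega),\qquad
\varsigma^2=\int_\omega|y|^2\phi^2\,dy .$$
The set $\Om_\omega$ has diameter $\pi$. We write $\lambda_1(\omega;q)$ for the first
Dirichlet eigenvalue of $-\Delta+q$ on $\omega$.

\begin{lemma}\label{l:ex}
We have
$$\lambda_1(\Om_\omega)\ge1+\lambda_1\Big(\omega;\frac{4|y|^2}{\pi^2}\Big),\qquad
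\lambda_2(\Om_\omega)\le4+\lambda_1(\omega)+(1+Cr)\frac{16}{\pi^2}\,\varsigma^2 .$$
\end{lemma}

\begin{proof}
The chord of $\Om_\omega$ over $y\in\omega$ is $\{|x|<\ell(y)\}$, where
$\ell(y)=(\pi^2/4-|y|^2)^{1/2}$. The first bound follows from Wirtinger's inequality on each
chord, since $\pi^2/(4\ell^2)\ge1+4|y|^2/\pi^2$.

For the second bound put $d=\frac\pi2-\ell$. Then $d=(1+O(r^2))|y|^2/\pi$ and
$|\nabla d|\le|y|$. Let $g$ be the function, odd in $x$, given for $0\le x\le\ell$ by
$$g(x,y)=\sin2x-\sin(2d)\Big(1-\frac{\ell-x}r\Big)_+ .$$
It vanishes at $x=0$ and at $x=\ell$. Integrating by parts in the terms which contain
$\sin2x$, we get
$$\int_0^\ell(g_x^2-4g^2)\,dx\le\sin4d+\frac{\sin^22d}r\le(1+Cr)\frac{4|y|^2}\pi .$$
Also $\int_0^\ell|\nabla_yg|^2dx\le Cr|y|^2$ and $\int_0^\ell g^2dx\ge\frac\pi4-Cr$. The
function $\phi g\in H^1_0(\Om_\omega)$ is odd in $x$, hence orthogonal to the ground state.
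Its Rayleigh quotient equals $\lambda_1(\omega)+\int\phi^2|\nabla g|^2/\int\phi^2g^2$, which
gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:john}{\rm (ii)}]
By scaling we may take $b_1=\pi/2$. Let $\alpha_j=c_0b_j$, with $c_0$ a small absolute
constant, and let $\omega=\{\sum_{j=2}^N|y_j|/\alpha_j<1\}$. Then $\Om_\omega$ lies between
the cross-polytope and the box with semi-axes $\frac\pi2,\alpha_2,\dots,\alpha_N$. So its
John semi-axes are comparable to the $b_j$. By Lemma \ref{l:ex}, its gap is at most
$3+C\varsigma^2$. It remains to show that
\begin{equation}\label{f:moment}
\int_\omega y_j^2\phi^2\le C\alpha_j^{2/3}\alpha_N^{4/3},\qquad 2\le j\le N .
\end{equation}
This is clear for $j=N$. For $j<N$, let $\Lambda_j\ge\pi^2/(4\alpha_N^2)$ be the first
eigenvalue of the section $\omega_j=\omega\cap\{y_j=0\}$. The parallel sections are copies of
$(1-|y_j|/\alpha_j)\omega_j$, so
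$$\lambda_1(\omega)\ge\Lambda_j\Big(1+\frac2{\alpha_j}\int_\omega|y_j|\phi^2\Big).$$
On the other hand, $\omega$ contains a right cylinder with base $(1-\theta)\omega_j$ and
height $2\theta\alpha_j$. With $\theta=\frac12(\alpha_N/\alpha_j)^{2/3}$ this gives
$$\lambda_1(\omega)\le\frac{\Lambda_j}{(1-\theta)^2}+\frac{\pi^2}{4\theta^2\alpha_j^2}
\le\Lambda_j(1+14\theta).$$
Thus $\int|y_j|\phi^2\le7\theta\alpha_j$. The $y_j$-marginal of $\phi^2dy$ is log-concave, so
Markov's inequality and \eqref{f:LS} imply \eqref{f:moment}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:plane}]
Take $\omega=(-\frac w2,\frac w2)$, for which $\varsigma^2=(\frac1{12}-\frac1{2\pi^2})w^2$.
After rescaling $\omega$ to unit length, regular perturbation theory gives
$\lambda_1(\omega;4y^2/\pi^2)=\lambda_1(\omega)+4\varsigma^2/\pi^2+O(w^6)$. By
Lemma \ref{l:ex},
$$\lambda_2(\Om_\omega)-\lambda_1(\Om_\omega)\le3+\frac{12}{\pi^2}\varsigma^2+O(w^3)
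=3+\frac{\pi^2-6}{\pi^4}\,w^2+O(w^3).\qedhere$$
\end{proof}

\section{The sharp constant in the plane}\label{s:plane}

We now prove the lower bound in Theorem \ref{t:plane}. The comparison with a one-dimensional
operator follows the approach of Jerison \cite{Je}; cross-sectional averages were used for
the Neumann problem in \cite{WX}. Here the ends of the domain contribute at the order we
want to compute. We account for them by shortening the interval on which the
one-dimensional operator acts.

It suffices to consider a sequence of smooth strictly convex domains, whose index we omit,
with $D=\pi$, $w\to0$ and $\Gamma\le3+w^2$. Choose coordinates so that
$$\Om=\{(x,y):x\in I,\ \alpha(x)<y<\beta(x)\}\subset(-\tfrac\pi2,\tfrac\pi2)\times(0,w),$$
and let $h=\beta-\alpha$. Then $|I|\ge(\pi^2-w^2)^{1/2}$. Since $w$ is the minimal width,
$h(x_*)=w$ at some $x_*\in I$. Set
$$\Lambda=\frac{\pi^2}{h^2}-\frac{\pi^2}{w^2},\qquad \kappa=\lambda_1-\frac{\pi^2}{w^2},\qquad
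\psi(x)^2=\int u^2\,dy,\qquad \mu_x=\frac{u(x,y)^2}{\psi(x)^2}\,dy .$$
The function $\Lambda$ is convex and nonnegative. From
$\frac12(\psi^2)''=\int(|\nabla u|^2-\lambda_1u^2)\,dy$ we get
\begin{equation}\label{f:psi}
-\psi''+(\Lambda+Q)\psi=\kappa\psi\quad\text{in }I,
\end{equation}
where $Q\ge0$ is defined by
$$Q\psi^2=\int\Big(u_y^2-\frac{\pi^2}{h^2}u^2\Big)dy
+\int\Big(u_x-\frac{\psi'}\psi u\Big)^2dy .$$
Below, $J$ denotes any compact subinterval of $(-\frac\pi2,\frac\pi2)$. Estimates involving
$J$ hold once $w$ is small enough, and $\|\cdot\|$ is the $L^2$ norm on a vertical section.

\medskip
{\it Step 1: a priori bounds.} We claim that
\begin{equation}\label{f:apriori}
\kappa\le C,\qquad \psi(x)\le C(\tfrac\pi2-|x|),\qquad
\psi\ge c_J\ \text{ and }\ \Lambda\le C_J\ \text{ on }J .
\end{equation}
Apply Proposition \ref{p:caps} with a small fixed $\rho$. The two caps are at distance at
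least $\pi-8\rho$. For small $w$, one of them therefore lies in $\{x>\frac\pi2-9\rho\}$ and
the other in $\{x<-\frac\pi2+9\rho\}$. So $\psi^2\ge c\rho^2$ at some point of each of these
two zones. As $\psi$ is log-concave, $\psi\ge c_J$ on $J$.

Next, $\kappa\ge\iint u_x^2+\int\Lambda\psi^2$, so that $\int_J\Lambda\le C_J\kappa$. Pick
$x_1\in[-1,1]$ with $|x_1-x_*|\ge\frac12$ and $\Lambda(x_1)\le C\kappa$. For $0<\theta<1$,
the set $\Om$ contains a rectangle with sides $\theta|x_1-x_*|$ and
$(1-\theta)w+\theta h(x_1)$. Hence $\kappa\le\theta\Lambda(x_1)+4\pi^2/\theta^2$, and a small
$\theta$ gives $\kappa\le C$. The bound on $\Lambda$ now follows from its convexity and the
integral bound on a larger interval. Finally, $\psi''\ge-\kappa\psi$ and $\psi$ vanishes at
the ends of $I$. Thus $|\psi'|\le\kappa\int\psi\le C$, which completes the proof of
\eqref{f:apriori}.

\medskip
{\it Step 2: separation of variables away from the ends.} Let
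$\phi=\sqrt{2/h}\,\sin(\pi(y-\alpha)/h)$. Write $u=\gamma(x)\phi+v$, with
$\int v\phi\,dy=0$ for every $x$. We claim that
\begin{equation}\label{f:Q}
\sup_J\|v\|\le C_Jw^2,\qquad \int_JQ\le C_Jw^4 .
\end{equation}
The functions $\alpha$ and $w-\beta$ are convex and nonnegative. By \eqref{f:apriori} they
are $O(w^3)$ on compact intervals, and hence so are their derivatives. It follows that
$\|\phi_x\|\le C_Jw^2$ on $J$, and that $\int_J(\gamma^2+\gamma'^2)\le C_J$.

Test the equation of $u$ with $v\chi^2$, where $\chi(x)$ is a cutoff function. We have
$\int\phi_yv_y\,dy=0$ and $\int\phi\,(v\chi^2)_x\,dy=-\chi^2\int\phi_xv\,dy$, so
$$\iint(v_y^2-\lambda_1v^2)\chi^2+\iint v_x(v\chi^2)_x
=\iint\gamma'\phi_xv\chi^2-\iint\gamma\phi_x(v\chi^2)_x .$$
Moreover $\|v_y\|^2\ge4\pi^2w^{-2}\|v\|^2\ge2\lambda_1\|v\|^2$. If $J$ lies in the interior
of $J'$, Young's inequality therefore gives
$$\int_J\|\nabla v\|^2\le C_{J,J'}\Big(w^4+\int_{J'}\|v\|^2\Big),\qquad
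\int_J\|v\|^2\le w^2\int_J\|\nabla v\|^2 .$$
Start from $\iint v^2\le1$ and apply these bounds on three nested intervals. We obtain
$\int_J(\|v\|^2+\|\nabla v\|^2)\le C_Jw^4$. The one-dimensional Sobolev inequality for
$x\mapsto\|v\|$ gives the first part of \eqref{f:Q}.

For the second part, note that $\|u_x-\psi'u/\psi\|$ is the distance from $u_x$ to the line
$\R u$. The distance from $\phi$ to this line is $\|v\|/\psi$. Hence
$$Q\psi^2\le\|v_y\|^2+\Big(\frac{|\gamma'|\,\|v\|}\psi+\|\gamma\phi_x+v_x\|\Big)^2,$$
and \eqref{f:Q} follows. By \eqref{f:apriori} and \eqref{f:Q} we also have, for each fixed
$x\in(-\frac\pi2,\frac\pi2)$,
\begin{equation}\label{f:TV}
\mu_x,\text{ rescaled to }(0,1),\text{ tends to }2\sin^2(\pi y)\,dy
\text{ in total variation.}
\end{equation}

\medskip
{\it Step 3: the effective interval.} Let $\hat\psi$ solve
$-\hat\psi''+\Lambda\hat\psi=\kappa\hat\psi$ in $I$, with the same Cauchy data as $\psi$ at
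$x=0$. Let $\hat I=(\hat x_-,\hat x_+)$ be the component of $\{\hat\psi>0\}$ containing $0$,
and put $\delta=\pi-|\hat I|$. By \eqref{f:psi},
\begin{equation}\label{f:wr}
(\psi'\hat\psi-\psi\hat\psi')'=Q\psi\hat\psi\ge0\quad\text{in }\hat I ,
\end{equation}
so that $\hat\psi\le\psi$ in $\hat I$. By \eqref{f:Q} and Gronwall's lemma,
$|\psi-\hat\psi|\le C_Jw^4$ on $J$. In particular $\hat I\supset J$ eventually, and
$\delta\to0$. We claim that $\hat I$ is compactly contained in $I$, and that
\begin{equation}\label{f:delta}
\delta\ge(1-o(1))\,\frac{w^2}{2\pi}\Big(\frac13-\frac2{\pi^2}\Big).
\end{equation}

Fix $x_0\in(0,\frac\pi2)$ such that $\sqrt\kappa\,(\frac\pi2-x_0)\le\frac\pi4$ along the
whole sequence. Let $S_0$ and $S_1$ solve the equation of $\hat\psi$, with Cauchy data
$(1,0)$ and $(0,1)$ at $x_0$. By Sturm comparison, $S_1$ is positive and increasing on
$(x_0,\sup I)$. Thus $\Theta=S_0/S_1$, whose derivative is $-1/S_1^2$, is convex there.

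Denote by $(x_-(y),x_+(y))$ the horizontal chord of $\Om$ at height $y$. By strict
convexity, $x_+(y)<\sup I$ except for one value of $y$. On subintervals of $(x_0,\sup I)$,
the form $\int(\xi'^2+(\Lambda-\kappa)\xi^2)$ is positive on $H^1_0$. Its minimum over
functions on $(x_0,b)$ with $\xi(x_0)=1$ and $\xi(b)=0$ is therefore attained at
$S_0-\Theta(b)S_1$, and it equals $\Theta(b)$. Chords contained in $\{x>x_0\}$ contribute
nonnegatively to the form. Integrating by parts and then estimating chord by chord, we get
\begin{align*}
-\psi\psi'(x_0)&=\iint_{\{x>x_0\}}(|\nabla u|^2-\lambda_1u^2)
\ge\iint_{\{x>x_0\}}\big(u_x^2+(\Lambda-\kappa)u^2\big)\\
&\ge\psi(x_0)^2\int\Theta(x_+(y))\,d\mu_{x_0}(y).
\end{align*}
Let $\bar x_+=\int x_+\,d\mu_{x_0}<\sup I$. By \eqref{f:wr} and Jensen's inequality,
$$-\frac{\hat\psi'}{\hat\psi}(x_0)\ge-\frac{\psi'}{\psi}(x_0)\ge\Theta(\bar x_+).$$
This means that $\hat\psi(\bar x_+)\le0$, so $\hat x_+\le\bar x_+$. In the same way,
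$\hat x_-\ge\int x_-\,d\mu_{-x_0}>\inf I$.

Since the diameter is $\pi$, we have $x_+(y)-x_-(y')\le\pi-(y-y')^2/(2\pi)$ for all $y,y'$.
Hence, for every coupling $\Pi$ of $\mu_{x_0}$ and $\mu_{-x_0}$,
$$\delta\ge\frac1{2\pi}\int(y-y')^2\,d\Pi .$$
By \eqref{f:TV}, we can choose $\Pi$ so that $y'=w-y$ outside a set of mass $o(1)$. Then
\eqref{f:delta} follows from $\int_0^1(2y-1)^2\,2\sin^2(\pi y)\,dy=\frac13-\frac2{\pi^2}$.

\medskip
{\it Step 4: comparison of the two weights.} From now on $\hat\psi$ is set equal to zero
outside $\hat I$. We claim that
\begin{equation}\label{f:weights}
\int Q\hat\psi^2\le C\delta,\qquad \int(\psi^2-\hat\psi^2)=o(\delta).
\end{equation}
By \eqref{f:apriori}, $\psi\le C\delta$ outside $\hat I$. As in Step 1, $|\hat\psi'|\le C$.
Integrating \eqref{f:wr} over $\hat I$ gives $\int Q\psi\hat\psi\le C\delta$, and so the first
bound holds.

For the second, fix $0<r<\frac\pi2-x_0$ and let $J=[r-\frac\pi2,\frac\pi2-r]$. The function
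$d=\psi-\hat\psi\ge0$ satisfies $d''+\kappa d\ge0$ on $(\frac\pi2-r,\hat x_+)$. This interval
has length at most $\pi/(4\sqrt\kappa)$. By the maximum principle, $d$ is at most twice the
larger of its two boundary values. The left end is treated in the same way. Thus
$d\le C\delta+C_Jw^4$ outside $J$, where also $\psi\le Cr$. We conclude that
$$\int(\psi^2-\hat\psi^2)\le Cr^2\delta+C_Jw^4,$$
with $C$ independent of $r$. Since $\delta\ge cw^2$ and $r$ is arbitrary, \eqref{f:weights}
is proved.

\medskip
{\it Step 5: conclusion.} Normalize $f$ so that $\int f^2d\mu=1$. Then $\int f\,d\mu=0$ and
$\int|\nabla f|^2d\mu=\Gamma$. By Lemma \ref{l:harnack}, $|f|+|\nabla f|\le C$. Set
$$g(x)=\int f\,d\mu_x,\qquad T(x)=\int f_y^2\,d\mu_x,\qquad \overline T=\int T\psi^2 .$$
The measure $\mu_x$ is log-concave on an interval of length at most $w$. By the
one-dimensional Payne--Weinberger inequality \cite{PW},
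$\int(f-g)^2d\mu_x\le w^2T/\pi^2$. Moreover,
$$g'-\int f_x\,d\mu_x=\frac2{\psi^2}\int(f-g)\,u\Big(u_x-\frac{\psi'}\psi u\Big)dy ,$$
and the right side is at most $w\sqrt{QT}$ in absolute value. Since $\nabla f$ is bounded,
it follows that $g'^2\le\int f_x^2\,d\mu_x+\frac12T+Cw^2Q$. Using $\hat\psi\le\psi$, the
boundedness of $g$ and \eqref{f:weights}, we obtain
$$\int g'^2\hat\psi^2\le\Gamma-\tfrac12\overline T+Cw^2\delta,\qquad
\min_{a\in\R}\int(g-a)^2\hat\psi^2\ge1-\frac{w^2}{\pi^2}\overline T-o(\delta).$$
Now $\hat\psi$ is the Dirichlet ground state of the convex potential $\Lambda$ on $\hat I$.
By Lavine's theorem \cite{La}, that is \eqref{f:AC} for $N=1$, the quotient of the two
left sides is at least $3\pi^2/|\hat I|^2\ge3+6\delta/\pi$. For small $w$ the terms in
$\overline T$ have the favourable sign, so $\Gamma\ge3+6\delta/\pi-o(\delta)$. Together with
\eqref{f:delta}, this gives
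$$\Gamma\ge3+(1-o(1))\,\frac{\pi^2-6}{\pi^4}\,w^2 ,$$
and completes the proof of Theorem \ref{t:plane}.\qed

\section{Appendix}

We work in the setting of Section \ref{s:defect}. The first assertion below is a standard
consequence of F.-Y.~Wang's dimension-free Harnack inequality \cite{Wa}. We recall his
argument, since our drift is singular at the boundary.

\begin{lemma}\label{l:harnack}
For $t\ge1$ we have $\|P_t\|_{L^1(\mu)\to L^\infty}\le\ee^{\pi^2}$. If moreover $\Gamma\le4$
and $\int f^2d\mu=1$, then $|f|+|\nabla f|\le C$.
\end{lemma}

\begin{proof}
Since $W$ is convex, the distance between two $L$-diffusions driven by the same Brownian
motion does not increase. Hence $|\nabla P_t\phi|\le P_t|\nabla\phi|$ for
$\phi\in C^1(\overline\Om)$. Let $\phi\in C_c^\infty(\Om)$. For $0\le r\le t$, the function
$$\phi_r=P_{t-r}\phi=u^{-1}\,\ee^{(t-r)(\Delta-V+\lambda_1)}(u\phi)$$
is smooth up to the boundary. Given $x,y\in\Om$, put
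$\theta(r)=P_r(\phi_r^2)\big(x+\frac rt(y-x)\big)$. Then
$$\theta'\ge P_r\Big(2|\nabla\phi_r|^2-2\frac{|x-y|}t|\phi_r||\nabla\phi_r|\Big)
\ge-\frac{|x-y|^2}{2t^2}\,\theta .$$
Therefore $(P_t\phi(x))^2\le\ee^{\pi^2/(2t)}P_t(\phi^2)(y)$. Integrating in $y$ with respect
to $\mu$ gives $\|P_{1/2}\|_{L^2(\mu)\to L^\infty}\le\ee^{\pi^2/2}$. The first assertion
follows by duality and the semigroup property.

For the second, $|f|=\ee^\Gamma|P_1f|\le C$. By Lemma \ref{l:occ}, for $z=(x,y)\in\cO$,
$$|f(y)-f(x)|\le2\Gamma\|f\|_\infty\,\nu_z(\cO)\le C\sin s_z\le C|y-x|.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF} V. Amato, D. Bucur, I. Fragal\`a, {\it The geometric size of the fundamental
gap}, arXiv:2407.01341.

\bibitem{AC} B. Andrews, J. Clutterbuck, {\it Proof of the fundamental gap conjecture},
J. Amer. Math. Soc. 24 (2011), 899--916.

\bibitem{AB} M. S. Ashbaugh, R. Benguria, {\it Optimal lower bound for the gap between the
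first two eigenvalues of one-dimensional Schr\"odinger operators with symmetric single-well
potentials}, Proc. Amer. Math. Soc. 105 (1989), 419--424.

\bibitem{Be} T. Beck, {\it Localization of the first eigenfunction of a convex domain},
arXiv:1910.04905.

\bibitem{vdB} M. van den Berg, {\it On condensation in the free-boson gas and the spectrum of
the Laplacian}, J. Statist. Phys. 31 (1983), 623--637.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, {\it On extensions of the Brunn--Minkowski and
Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an
application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{CH} R. Chen, D. Hauer, {\it Fundamental gaps for the Dirichlet $p$-Laplacian on
convex domains}, arXiv:2608.13443.

\bibitem{GLL} F. Gong, H. Li, D. Luo, {\it A probabilistic proof of the fundamental gap
conjecture via the coupling by reflection}, Potential Anal. 44 (2016), 423--442.

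\bibitem{Gu} O. Gu\'edon, {\it Kahane--Khinchine type inequalities for negative exponent},
Mathematika 46 (1999), 165--173.

\bibitem{Je} D. Jerison, {\it The diameter of the first nodal line of a convex domain},
Ann. of Math. 141 (1995), 1--33.

\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits, {\it Isoperimetric problems for convex
bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995), 541--559.

\bibitem{La} R. Lavine, {\it The eigenvalue gap for one-dimensional convex potentials},
Proc. Amer. Math. Soc. 121 (1994), 815--821.

\bibitem{LR} T. Lindvall, L. C. G. Rogers, {\it Coupling of multidimensional diffusions by
reflection}, Ann. Probab. 14 (1986), 860--872.

\bibitem{LS} L. Lov\'asz, M. Simonovits, {\it Random walks in a convex body and an improved
volume algorithm}, Random Structures Algorithms 4 (1993), 359--412.

\bibitem{Ni} L. Ni, {\it Estimates on the modulus of expansion for vector fields solving
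nonlinear equations}, J. Math. Pures Appl. 99 (2013), 1--16.

\bibitem{PW} L. E. Payne, H. F. Weinberger, {\it An optimal Poincar\'e inequality for convex
domains}, Arch. Rational Mech. Anal. 5 (1960), 286--292.

\bibitem{SWYY} I. M. Singer, B. Wong, S.-T. Yau, S. S.-T. Yau, {\it An estimate of the gap of
the first two eigenvalues in the Schr\"odinger operator}, Ann. Scuola Norm. Sup. Pisa Cl.
Sci. 12 (1985), 319--333.

\bibitem{Wa} F.-Y. Wang, {\it Logarithmic Sobolev inequalities on noncompact Riemannian
manifolds}, Probab. Theory Related Fields 109 (1997), 417--424.

\bibitem{WX} H. Wang, G. Xu, {\it The first Neumann eigenvalue and the width},
arXiv:2407.13984.

\bibitem{Yau} S.-T. Yau, {\it Nonlinear analysis in geometry}, Monographies de
L'Enseignement Math\'ematique 33, Geneva, 1986.

\bibitem{YZ} Q. H. Yu, J. Q. Zhong, {\it Lower bounds of the gap between the first and second
eigenvalues of the Schr\"odinger operator}, Trans. Amer. Math. Soc. 294 (1986), 341--349.

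\end{thebibliography}

\end{document}
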